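\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathscr F}
\newcommand{\E}{\mathscr E}
\newcommand{\J}{\mathscr J}
\newcommand{\La}{\Lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\x}{\times}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step~#1.} \emph{#2}\par\noindent}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
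\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Lab}{Lab}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Finite classifying spaces for automorphisms of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the outer automorphism group of every compact special group is of type VF. In particular, it is finitely presented. The same holds relative to any finite set of finitely generated subgroups. More precisely, these groups are virtually iterated extensions of finite-index subgroups of special groups, integral general linear groups, mapping class groups and Fouxe-Rabinovitch groups.
\end{abstract}

\maketitle

\section{Introduction}

A group is of \emph{type F} if it has a finite classifying space, and of \emph{type VF} if some finite-index subgroup does. Type VF implies finite presentability and type $F_\infty$, and it is the strongest of the usual finiteness properties that a group with torsion can have. The group $\Out(G)$ is of type VF when $G$ is free abelian \cite{BS} or free \cite{CV}, and more generally when $G$ is toral relatively hyperbolic \cite{GL15}, a right-angled Artin group \cite{DW}, or free-by-cyclic \cite{AGHW}.

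Less is known for the (compact) special groups of Haglund and Wise \cite{HW}. Here Fioravanti proved that $\Out(G)$ has finite virtual cohomological dimension \cite{F25}, and then that it is finitely generated \cite{F26}. To our knowledge, finite presentability was open even for finite-index subgroups of right-angled Artin groups. We prove the following.

\begin{thmintro}\label{A}
For every special group $G$, the groups $\Out(G)$ and $\Aut(G)$ are of type VF. In particular, they are finitely presented.
\end{thmintro}

The proof requires a relative statement. For a finite set $\F$ of finitely generated subgroups of $G$, let $\Aut(G;\F^t)$ consist of the automorphisms that are \emph{inner on} each $E\in\F$, that is, that agree on $E$ with an inner automorphism of $G$. Its image $\Out(G;\F^t)$ is a \emph{McCool group} of $G$. When $\F$ is the set of factors $G_i$ in a decomposition $G=G_1*\dots*G_k*F_r$, this is a \emph{Fouxe-Rabinovitch group}.

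Call a group \emph{poly-classical} if it has a finite subnormal series in which each quotient is of type F and is a finite-index subgroup of one of the following: a special group, $\GL_n(\Z)$, the mapping class group of a compact surface, or a Fouxe-Rabinovitch group of a special group. Poly-classical groups are of type F.

\begin{thmintro}\label{B}
Every McCool group of a special group is virtually poly-classical.
\end{thmintro}

For right-angled Artin groups with $\F$ consisting of standard parabolic subgroups, this is due to Day and Wade \cite{DW}. For general $\F$, type VF appears to be new even for right-angled Artin groups. The closest results there are Day's finite presentations for stabilisers of conjugacy classes \cite{Day} and Abgrall's work on untwisted McCool groups \cite{Abg}.

We record two consequences. The first answers the question of Roy and Ventura on finite presentability of stabilisers \cite[Question~6.1]{RV}. The second extends finite generation to some groups with torsion.

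\begin{corintro}\label{C}
If $G$ is special and $E\leq G$ is finitely generated, then the pointwise stabiliser of $E$ in $\Aut(G)$ is of type VF.
\end{corintro}

\begin{corintro}\label{D}
If $G'$ has a normal special subgroup whose index is a power of a prime $p$, then $\Out(G')$ is of type $FP_\infty$ over $\mathbb F_p$. In particular, it is finitely generated.
\end{corintro}

We do not know whether Theorem~\ref{A} holds for all virtually special groups.

\smallskip
{\bf On the proof.}
We use the generation theorem of \cite{F26} as a black box (Theorem~\ref{gen}). As in \cite{DW}, the plan is to map a McCool group $O$ virtually onto a known group, with kernel essentially a smaller McCool group. A dimension count in a representation variety shows that this process stops.

The difficulty is to identify images. Dehn twists naturally generate subgroups of direct products, and finitely generated subgroups of direct products are often not finitely presented. To rule this out, we consider the maximal subgroups on which $O$ is virtually inner, and we study how $O$ moves two of them relative to each other. We show that a twist and a conjugate that does not commute with it give a new splitting, whose edge group has a larger centraliser (Proposition~\ref{pair}). This plays the role of separating intersections of links in graph products \cite{GPR}. It forces the image to be virtually a product of special groups. Trees of cylinders \cite{GL11} then show that this situation always arises, unless there is an arithmetic, mapping class or Fouxe-Rabinovitch quotient.

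\smallskip
{\bf Structure of the paper.}
Sections~\ref{s:special} and~\ref{s:twists} collect tools. Section~\ref{s:abelian} deals with abelian subgroups, and Section~\ref{s:quotient} passes to an irreducible subquotient of $G$. Section~\ref{s:floes} contains the main argument. Section~\ref{s:surfaces} treats surfaces and free products, and Section~\ref{s:proofs} completes the proofs.

\section{Special groups}\label{s:special}

After recalling standard facts, we prove a chain condition for McCool groups and a lemma on extensions.

\subsection{Preliminaries}
Throughout, $G$ is a convex-cocompact subgroup of a right-angled Artin group $\A_\Gamma$. We write $Z(X)$ and $N(X)$ for centralisers and normalisers in $G$, adding a subscript for other ambient groups. We set $x^g=\ad(g)(x)=gxg^{-1}$. A group is \emph{strongly irreducible} if no finite-index subgroup is a nontrivial direct product.

\begin{lem}\label{basics}
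Let $H\leq G$ be convex-cocompact.
\begin{enumerate}
\item Two elements of $G$ commute or freely generate a free group. Hence roots are unique, centralisers are root-closed, and
\begin{equation}\label{star}
x \text{ commutes with } x^g \quad\Longrightarrow\quad x^g=x.
\end{equation}
\item Centralisers, and finite intersections of convex-cocompact subgroups, are convex-cocompact. Chains of centralisers have bounded length. An abelian centraliser contains only finitely many centralisers. For $x\neq1$, the group $Z(x)$ is cyclic or virtually a nontrivial product.
\item The group $H$ is special and a virtual retract of $G$. Its quotient by its centre is special. If $H^g\leq H$, then $H^g=H$.
\item The normaliser $N(H)$ is convex-cocompact and virtually of the form $H\x H^\perp$.
\item The group $H$ is virtually the product of its centre and of subgroups $Y_1,\dots,Y_k$ that are convex-cocompact, strongly irreducible, nontrivial, centreless and normalised by $N(H)$. We call the $Y_i$ the \emph{factors} of $H$.
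\item If a $G$-tree has convex-cocompact edge groups, then it has convex-cocompact vertex groups.
\end{enumerate}
\end{lem}

Item~(1) is \cite{Bau}. The rest follows from \cite{Ser,HW}, \cite[Section~2.1]{F25} and \cite[Lemmas~2.2, 2.7, 2.9]{F26}. In~(5), the $Y_i$ are intersections of $H$ with irreducible factors of its parabolic closure, which is why $N(H)$ normalises them.

\begin{lem}\label{normal}
If $Y$ is a factor and $1\neq Y_0\lhd Y$, then $Z(Y_0)=Z(Y)$.
\end{lem}
\begin{proof}
The group $Y\cap Z(Z(Y_0))$ is nontrivial, convex-cocompact and normal in $Y$. By Lemma~\ref{basics}(4) and strong irreducibility, it has finite index in $Y$. Being root-closed in $Y$, it equals $Y$.
\end{proof}

\subsection{Frozen subgroups}
Let $O\leq\Out(G)$. For $E\leq G$, let $O_E\leq O$ consist of the classes that are inner on $E$. We say that $E$ is \emph{frozen} if $O_E$ has finite index in $O$. An element is frozen if the cyclic group it generates is. A subgroup, or an ordered pair of subgroups, is \emph{periodic} if its conjugacy class has finite $O$-orbit. Let $\ell$ denote translation length in the universal cover of the Salvetti complex.

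\begin{lem}\label{length}
A finitely generated subgroup $E$ is frozen if and only if $\ell$ is bounded on the $O$-orbit of each element of $E$.
\end{lem}
\begin{proof}
Let $S\ni1$ be a finite generating set of $E$. By \cite[Lemma~5.10]{F26}, some point is moved by all elements of $\varphi(S)$ by at most $\frac32|\Gamma|\sum_{s\in S^2}\ell(\varphi(s))$. We can take this point in a $G$-cocompact convex subcomplex. So bounded lengths leave finitely many possibilities for $\varphi|_E$ up to conjugacy. The converse is clear.
\end{proof}

In particular, $E$ is frozen if each of its elements has a nontrivial power that is a product of commuting frozen elements.

\subsection{A chain condition}
The next result is a weak analogue of the chain condition in \cite{GL15}.

\begin{prop}\label{chain}
There is no infinite chain $O_1>O_2>\cdots$ of McCool groups of $G$ in which all inclusions have infinite index.
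\end{prop}
\begin{proof}
We first construct a representation $\theta$ of $\A_\Gamma$ over $\Z[t^{\pm1}]$, in the spirit of the Tits representation, such that $\ell(g)$ is bounded in terms of the characteristic polynomial of $\theta(g)$. Take a basis vector $e_s$ for each letter $s=v^{\pm1}$ with $v\in\Gamma$. Define linear forms by $f_s(e_{s'})=0$ if $s'=s^{-1}$ or if the underlying vertices are adjacent, and $f_s(e_{s'})=1$ otherwise. Put $\pi_s=e_s\otimes f_s$. The $\pi_s$ are idempotents, and $\pi_s\pi_{s'}=0$ whenever $f_s(e_{s'})=0$. Hence
\[ \theta(s)=I+(t-1)\pi_s+(t^{-1}-1)\pi_{s^{-1}} \]
defines a representation.

Write $g$ as a reduced word. Call a subsequence of its letters a \emph{chain} if no two consecutive terms have adjacent underlying vertices. Let $m$ be the maximal length of a chain. The occurrences of any one vertex form a chain, so $m\geq|g|/|\Gamma|$. When we expand $\theta(g)$, only chains give nonzero terms. The coefficient of $t^m$ is the sum of the non-negative matrices $\pi_{s_1}\cdots\pi_{s_m}$ over the chains of length $m$. In such a chain no two consecutive letters are inverse, since reducedness would let us insert a letter between them. So this coefficient is nonzero, and $\deg\theta(g)\geq|g|/|\Gamma|$.

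Let $\delta$ be the largest degree of a coefficient of the characteristic polynomial of $\theta(g)$. By Cayley--Hamilton, $\deg\theta(g^n)\leq n\delta+O(1)$. Thus $\ell(g)\leq|\Gamma|\delta$.

Now let $k$ be an algebraic closure of $\mathbb Q(t)$. Let $V(O)$ be the Zariski closure of $\{\theta\circ\varphi\mid[\varphi]\in O\}$ in $\Hom(G,\GL_{2|\Gamma|}(k))$. It suffices to show that a McCool group $O'=\Out(G;\F^t)\leq O$ with $\dim V(O')=\dim V(O)$ has finite index in $O$.

The two varieties share an irreducible component, which contains $\theta\circ\varphi_0$ for some $[\varphi_0]\in O'$. Precomposition permutes the components of $V(O)$. So $\theta\circ\varphi_0\varphi\in V(O')$ for all $\varphi$ in a finite-index subgroup of the preimage of $O$ in $\Aut(G)$. If $g$ lies in a member of $\F$, the characteristic polynomial of the image of $g$ is constant on $V(O')$. Hence $\ell(\varphi_0\varphi(g))$ is bounded, and so is $\ell(\varphi(g))$. By Lemma~\ref{length}, the members of $\F$ are frozen for $O$, as required.
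\end{proof}

\subsection{Extensions}
Poly-classical groups are closed under extensions and under passing to finite-index subgroups. Virtual properties behave less well under extensions, so we need the following.

\begin{lem}\label{ext}
Let $1\to O'\to O\to M\to1$ be exact, with $O'$ virtually poly-classical. Then $O$ is virtually poly-classical in each of the following cases.
\begin{enumerate}
\item[(a)] $M$ is virtually special; for instance, $M$ is finitely generated and virtually abelian.
\item[(b)] $M$ is virtually poly-classical, and there is a homomorphism $f\colon\wt M\to O$ such that $\wt M\to M$ has finite-index image and its kernel $C$ has the following property: each finite-index subgroup of $C$ contains $C\cap\wt M_1$ for some finite-index subgroup $\wt M_1\leq\wt M$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a poly-classical, characteristic, finite-index subgroup $O''\leq O'$. It suffices to find a finite-index subgroup $O_1\leq O$ with $O_1\cap O'\leq O''$. In case~(a), $M$ is residually finite and good in the sense of Serre \cite{Sch}. So $O/O''$ is residually finite \cite[I.2.6]{Serre}, and $O_1$ exists. In case~(b), choose $\wt M_1$ with $f(C\cap\wt M_1)\leq O''$ and take $O_1=O''f(\wt M_1)$.
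\end{proof}

\section{Dehn twists}\label{s:twists}

This section fixes notation for twists, recalls the generation theorem and constructs two kinds of maximal splittings.

\subsection{Multipliers}
Trees are simplicial and actions have no inversions. An \emph{$\F$-tree} is a $G$-tree in which the members of $\F$ are elliptic. The \emph{bridge} between two elliptic subgroups is a shortest segment joining their fixed sets.

A tree $T$ \emph{dominates} $T'$ if there is an equivariant map $T\to T'$ taking vertices to vertices and edges to geodesics. The image of a bridge or an axis then contains every edge of the corresponding bridge or axis of $T'$. If an edge $f$ is mapped over $f'$, then $G_f\leq G_{f'}$.

A covering of a tree by subtrees that pairwise share at most a vertex has a \emph{dual tree}. This is the bipartite incidence graph of subtrees and vertices \cite{Gui}.

Let $T$ be a one-edge splitting with an oriented edge $e$, and let $1\neq z\in Z(G_e)$ fix an endpoint of $e$. The \emph{multiplier} of the edge $ge$ is $z^g$. For vertices $x,y$, let $w(x,y)$ be the ordered product of the multipliers along $[x,y]$, with exponents $\pm1$ according to orientation. The \emph{Dehn twist} based at $x$ is the automorphism
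\[ \tau_x(g)=w(x,gx)\,g. \]
Its outer class does not depend on $x$, and it is the usual one \cite[Definition~3.1]{F26}. The twist is \emph{relative to $\F$} if $T$ is an $\F$-tree.

On the stabiliser of a vertex $y$, the twist $\tau_x$ is conjugation by $w(x,y)$. The power $\tau_x^n$ is the twist with multiplier $z^n$. The map $\Phi(y)=w(x,y)y$ is a $\tau_x$-equivariant automorphism of $T$, and it takes edges with multiplier $\zeta$ to edges with multiplier $\tau_x(\zeta)$.

By \eqref{star}, distinct multipliers do not commute. Hence every edge fixed by a multiplier $\zeta$ has multiplier $\zeta$. Conversely, every edge with multiplier $\zeta$ meets $\Fix(\zeta)$. So these edges form a subtree $T_\zeta$, whose stabiliser is $Z(\zeta)$. We write $T^\flat$ for the tree dual to the covering by the $T_\zeta$.

Collecting terms gives the \emph{reduced form} $w(x,y)=\zeta_1^{n_1}\cdots\zeta_r^{n_r}$, where $n_i\neq0$ and no two $\zeta_i$ commute. Setting $w_i=\zeta_1^{nn_1}\cdots\zeta_i^{nn_i}$, we have
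\begin{equation}\label{bend}
\tau_x^n(\zeta_i)=w_{i-1}\zeta_iw_{i-1}^{-1}.
\end{equation}

\subsection{The generators}

\begin{thm}[{\cite[Theorem~8.1]{F26}}]\label{gen}
Every McCool group $\Out(G;\F^t)$ is finitely generated. It is virtually generated by Dehn twists and pseudo-twists relative to $\F$.
\end{thm}

We need only the following part of the definition of a pseudo-twist $\sigma\in\Aut(G;\F^t)$ \cite[Definition~3.19]{F26}. It is attached to an abelian centraliser $A$, taken from an $\Aut(G)$-invariant family with finitely many conjugacy classes. There is a possibly trivial amalgam $G=Z(A)*_LW$ relative to $\F$ such that $\sigma$ is the identity on $W$. Moreover, $\sigma$ preserves $A$ and is the identity on a subgroup $N_0\leq Z(A)$ with $AN_0$ of finite index in $Z(A)$. Since roots are unique in $Z(A)/A$, it follows that $\sigma(x)\in xA$ for all $x\in Z(A)$.

\subsection{Maximal splittings}

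\begin{lem}\label{jsj}
Let $C\leq G$ be finitely generated. Among the $(\F\cup\{C\})$-trees whose edge groups are conjugate into $C$, there is one that dominates all others. We can choose it cocompact with finitely generated edge groups, and we denote it by $U(C)$.
\end{lem}
\begin{proof}
All these trees are universally elliptic, so we can take a JSJ tree \cite[Theorem~2.20]{GL17}.
\end{proof}

An \emph{$N$-peripheral tree} is an $\F$-tree with a vertex $v$ whose stabiliser is $N$. Its \emph{boundary family} consists of the stabilisers of the edges at $v$, and of the conjugates of members of $\F$ contained in $N$. The next lemma is a non-abelian version of \cite[Corollary~3.13]{F26}; compare also \cite{Bow}.

\begin{lem}\label{periph}
Let $N\leq G$ be convex-cocompact and self-normalising. There is a cocompact $N$-peripheral tree whose boundary family $\E(N)$ has the following properties.
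\begin{enumerate}
\item Every member of $\E(N)$ is $N$-conjugate into one of finitely many finitely generated members.
\item For every $N$-peripheral tree, each member of $\E(N)$ is contained in a member of its boundary family.
\end{enumerate}
In particular, elements of $\Aut(G;\F^t)$ preserving $N$ preserve the set of subgroups of members of $\E(N)$.
\end{lem}
\begin{proof}
If $N$ fixes an edge in every $N$-peripheral tree, take the tree of $N*_NG$. Otherwise, start with $U(N)$. Collapse orbits of edges whose endpoints lie in distinct orbits and whose stabiliser equals that of an endpoint, until none is left. The resulting tree $T$ has the same elliptic subgroups as $U(N)$. Let $v$ be a vertex fixed by $N$.

Let $(T_1,v_1)$ be any $N$-peripheral tree in which $N$ fixes no edge. After collapsing the edges that miss the orbit of $v_1$, we have an equivariant map $T\to T_1$. It sends $v$ to $v_1$, so $G_v=N$. Suppose that a neighbour $v'$ of $v$ is also sent to $v_1$. Then $G_{v'}\leq N$ fixes $[v,v']$, so $v'=gv$ for some $g$. Hence $N^g\leq N$ and $g\in N$, which is absurd. So the stabiliser of each edge at $v$ fixes an edge at $v_1$, proving~(2).

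For~(1), note that two conjugates of a member of $\F$ that fix only $v$ are conjugate in $N$.
\end{proof}

\begin{rmk}\label{extend}
We recall the standard extension procedure \cite{Lev}. Given a cocompact $V$-peripheral tree, list subgroups $E_1,\dots,E_m$ as in Lemma~\ref{periph}(1), including one for each $V$-orbit of edges at $v$. Consider the tuples $(\alpha;\lambda_1,\dots,\lambda_m)$ with $\alpha\in\Aut(V)$, $\lambda_j\in V$ and $\alpha|_{E_j}=\ad(\lambda_j)|_{E_j}$. They form a group under $(\alpha;\lambda_j)(\alpha';\lambda_j')=(\alpha\alpha';\alpha(\lambda_j')\lambda_j)$. There is a homomorphism from this group to $\Out(G;\F^t)$ sending each tuple to the class of an extension of $\alpha$.
\end{rmk}

\section{Abelian centralisers}\label{s:abelian}

We prove Theorem~\ref{B} by contradiction. By Proposition~\ref{chain}, we can make the following assumption, which stays in force until Section~\ref{s:proofs}.

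\begin{ass}\label{ass}
The group $O=\Out(G;\F^t)$ is not virtually poly-classical, but every McCool group contained in $O$ with infinite index is.
\end{ass}

The words frozen and periodic now refer to $O$. Adding a finitely generated frozen subgroup to $\F$ replaces $O$ with a finite-index subgroup. This affects neither the assumption nor these two notions, and we do it freely.

\begin{prop}\label{abelian}
Every periodic abelian centraliser is frozen.
\end{prop}
\begin{proof}
Let $A$ be a minimal counterexample. Its frozen elements form a direct summand $A_0$, which we add to $\F$. Every centraliser properly contained in $A$ is periodic by Lemma~\ref{basics}(2), so it lies in $A_0$. By \eqref{star}, the group $N=Z(A)$ equals $N(A)$ and is self-normalising.

The stabiliser in $O$ of the conjugacy class of $A$ acts on $A$, fixing $A_0$ pointwise, with kernel $O_A$. If $A/A_0\cong\Z$, the image is virtually abelian, and Lemma~\ref{ext}(a) contradicts Assumption~\ref{ass}. So $A/A_0$ has rank at least $2$. Hence a centraliser that contains a corank-one subgroup of $A$ contains $A$.

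Let $L$ be the intersection of the kernels of the homomorphisms $N\to\Z$ that vanish on all members of $\E(N)$. Put $A_1=A\cap L$. This group is periodic and contains $A_0$.

\smallskip\noindent
{\bf Claim.} \emph{Each twist or pseudo-twist $\sigma$ relative to $\F$ has a representative that preserves $A$ and acts trivially on $A_1/A_0$.}

\smallskip
We first make an observation. Suppose that $\sigma(x)=x\eta(x)$ on $N$, where $\eta\colon N\to A$ is a homomorphism that vanishes on the incident edge groups of some $N$-peripheral tree. By \eqref{star}, $\eta$ also vanishes on the conjugates of members of $\F$ inside $N$. So it vanishes on $L$, and the claim holds for $\sigma$.

Let $\sigma$ be a twist on a tree $T$. We may assume that $A$ has an axis, which is then $N$-invariant. A multiplier $\zeta$ on the axis commutes with a corank-one subgroup of $A$, hence with $A$. Being elliptic, it fixes the axis, so it is the multiplier of all edges of the axis. Basing $\sigma$ on the axis, we get $\sigma(x)=x\zeta^{\eta(x)}$ on $N$, for a homomorphism $\eta\colon N\to\Z$ that vanishes on elliptic elements.

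We may assume that $\eta(A)\neq0$. Some $\sigma^n(A)$ with $n>0$ is conjugate to $A$ and commutes with $A$. So it equals $A$, and therefore $\zeta\in A$. If $\zeta\in A_0$, we are done. Otherwise $Z(Z(\zeta))=A$, so $Z(\zeta)=N$, and the observation applies to $T^\flat$.

Now let $\sigma$ be a pseudo-twist attached to $A'$, with amalgam $Z(A')*_{L'}W$. If $A$ had an axis, a corank-one subgroup of $A$ would lie in a conjugate of $Z(A')$, and then so would $A$. Hence $A$ is elliptic. If $A$ is conjugate into $W$, then $\sigma$ is inner on $A$. Otherwise, after conjugating, $A$ fixes only the vertex of $Z(A')$. Then $Z(A)\leq Z(A')$, so $A'\leq A$. If $A'\neq A$, then $A'\leq A_0$ and we are done. If $A'=A$, the observation applies. This proves the claim.

\smallskip
By the claim and Theorem~\ref{gen}, a finite-index subgroup of $O$ acts on $A_1$ through the abelian group $\Hom(A_1/A_0,A_0)$. By Lemma~\ref{ext}(a), $A_1$ must be frozen. So $A_1=A_0$.

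Write $A=A_0\oplus V$. A finite-index subgroup of $O$ maps to $\GL(A/A_0)=\GL(V)$. The kernel is an extension of $O_A$ by a subgroup of $\Hom(V,A_0)$, so it is virtually poly-classical.

As $V$ embeds in the free abelian group $N/L$, there is $L\leq N_0\lhd N$ such that $N/N_0$ is free abelian and contains $V$ with finite index. Then $N$ has finite index in $N/N_0\x N/V$. As in \cite[Lemma~3.24]{F26}, the automorphisms $(\alpha,\mathrm{id})$ preserving $N$ and $V$ form a group isomorphic to a finite-index subgroup of $\GL(V)$. They fix $L$ pointwise, so they extend to $G$ by Remark~\ref{extend}. Now Lemma~\ref{ext}(b) applies with $C=1$, a contradiction.
\end{proof}

We add to $\F$ the abelian centralisers to which pseudo-twists are attached, one from each conjugacy class. A pseudo-twist is then the identity on $A$ by \eqref{star}, hence on $Z(A)$, hence on $G$. So from now on \emph{$O$ is virtually generated by finitely many Dehn twists relative to $\F$}, and this persists when $\F$ is enlarged.

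\section{The irreducible quotient}\label{s:quotient}

Here we choose a smallest canonical subgroup that is not frozen, and we divide its normaliser by its centraliser.

We use the hierarchy $\mathfrak H(G)$ of \cite[Definition~5.3, Proposition~5.6]{F26}. It is an $\Aut(G)$-invariant family of convex-cocompact subgroups that contains $G$ and has finitely many conjugacy classes. Each $H\in\mathfrak H(G)$ has the following properties.
\begin{itemize}
\item The centre and the extended factors of $H$ lie in $\mathfrak H(G)$. The extended factors are centralisers. They are the root-closures of the products of one factor of $H$ with the centre, or $H$ itself if $H$ is abelian.
\item Suppose that $H$ has a single factor $H_0$. Then $\mathfrak H(G)$ contains the \emph{junctures} of $H$, namely the maximal subgroups $H\cap Z(g)$ with $g\notin N(H)$. It also contains the root-closure of the product of the centre with each maximal virtual product in $H_0$. These are proper subgroups, forming finitely many $H$-conjugacy classes \cite[Lemmas~2.1, 2.11, 5.1]{F26}.
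\end{itemize}

Since $O$ is infinite, $G$ is not frozen. Fix a minimal non-frozen $H\in\mathfrak H(G)$. By Lemma~\ref{length}, some extended factor of $H$ is not frozen, so it equals $H$. Thus $H$ is a centraliser. By Proposition~\ref{abelian}, it is non-abelian, with a single factor $H_0$. Its centre $A$ is frozen, and we add $A$ to $\F$. Set
\[ K=Z(H),\qquad N=N(H)=N(K),\qquad \La=N/K. \]

We have $Z(H_0)=K$. Indeed, $H_0$ is not frozen, so it lies in no juncture. An element centralising $H_0$ therefore normalises $H$, and so centralises $A$ by \eqref{star}. As $H_0$ is a factor of $N$, it follows that $N$ is self-normalising.

Let $\A_\Delta$ be the parabolic closure of $H_0$, after conjugating. Then $N\leq\A_\Delta\x\A_{\Delta^\perp}$. As in \cite[Lemma~2.7]{F26}, the projection to $\A_\Delta$ has kernel $K$ on $N$, and its image contains $H_0$ with finite index. So $\La$ is special, and the map $N\to\La$ does not increase $\ell$.

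We use bars for images in $\La$, and we write $\wt B\leq N$ for the preimage of $B\leq\La$. By \eqref{star}, elements $z\in H$ and $n\in N$ commute if and only if $\bar z$ and $\bar n$ do.

The stabiliser $O^0\leq O$ of the conjugacy class of $H$ maps to $\Out(\La)$. So we can speak of frozen and periodic subgroups of $\La$. For $B\leq\La$, let $O(B)\leq O^0$ consist of the classes whose image in $\Out(\La)$ is inner on $B$.

\begin{lem}\label{transfer}
A finitely generated $B\leq\La$ is frozen if and only if $E=\wt B\cap H$ is. If $B$ is not frozen, then $O(B)$ is virtually poly-classical.
\end{lem}
\begin{proof}
By Lemma~\ref{length} applied in $\La$, the group $O_E\cap O(B)$ has finite index in $O_E$. So $B$ is frozen if $E$ is.

Each class in $O(B)$ has a representative that acts on $E$ by $x\mapsto x\eta(x)$, with $\eta\in\Hom(E,A)$. By \eqref{star}, $\eta$ is unique, and this defines a homomorphism $O(B)\to\Hom(E,A)$ with kernel $O_E\cap O(B)$. If $E$ is not frozen, Lemma~\ref{ext}(a) shows that $O(B)$ is virtually poly-classical. In particular, $O(B)$ then has infinite index in $O$.
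\end{proof}

By \emph{adding $B$ to $\F$}, we mean adding $\wt B\cap H$. Then $\wt B$ is elliptic in each $\F$-tree in which $K$ is.

Let $\J$ be the set of images in $\La$ of the subgroups in the second bullet point above. These are frozen, by minimality of $H$. A nontrivial element of $\La$ is \emph{generic} if none of its nontrivial powers lies in a member of $\J$. An element $z\in H$ is generic if $\bar z$ is.

\begin{lem}\label{generic}
\begin{enumerate}
\item For $1\neq\lambda\in\La$, the group $Z_\La(\lambda)$ is cyclic or virtually contained in a member of $\J$. So it is frozen as soon as it contains a nontrivial frozen element.
\item If a centraliser $Z$ of $G$ is properly contained in $H$, then $\ov Z$ is cyclic or virtually contained in a member of $\J$.
\item If $z\in H$ is generic and $K^g\leq Z(z)$, then $g\in N$. In particular, every $G$-conjugate of $z$ that lies in $H$ is generic.
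\end{enumerate}
\end{lem}
\begin{proof}
Part~(1) follows from Lemma~\ref{basics}(2). In part~(2), $Z$ commutes with some $g\notin K$. If $g\notin N$, then $Z$ lies in a juncture. Otherwise, apply part~(1) to $\bar g$.

For part~(3), note that $Z(z)$ is the preimage in $N$ of the cyclic group $Z_\La(\bar z)$. If $K^g\leq K$, then $g\in N$. Otherwise, $K^g$ contains an element $hk$, where $k\in K$ and $h\in H_0$ is generic with $Z(h)=Z(z)$. By \cite{Ser}, we have $Z(hk)\leq Z(h)$. As $z^g$ centralises $K^g$, it commutes with $z$. So $g\in Z(z)\leq N$ by \eqref{star}.
\end{proof}

When $K$ is elliptic in a $G$-tree, the group $\La$ acts on $\Fix(K)$. Actions of subgroups of $\La$ always refer to this subtree.

\begin{lem}\label{twists}
Every Dehn twist relative to $\F$ lies in $O^0$. If it is nontrivial in $\Out(\La)$, then $K$ is elliptic and all multipliers on $\Fix(K)$ lie in $H\setminus A$.
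\end{lem}
\begin{proof}
If $K$ contains a loxodromic element, then $H$ translates along its axis, so $[H_0,H_0]$ fixes the axis. By Lemma~\ref{normal}, $Z([H_0,H_0])=K$, so the multipliers on the axis lie in $K$. Based on the axis, the twist fixes $[H_0,H_0]$ pointwise. It therefore preserves $K$ and $H$, and it acts trivially on $\La$.

If $K$ is elliptic, the twist based in $\Fix(K)$ fixes $K$ pointwise, so it preserves $H$. The multipliers on $\Fix(K)$ lie in $Z(K)=H$. If one of them lies in $A$, then they all coincide, and the twist acts trivially on $\La$.
\end{proof}

We call a twist relative to $\F$ \emph{active} if it is nontrivial in $\Out(\La)$.

\section{Floes}\label{s:floes}

A \emph{floe} is a maximal nontrivial frozen subgroup of $\La$. We show that floes are convex-cocompact, and then we study how $O$ moves two of them relative to each other.

\subsection{Existence}

\begin{lem}\label{floes}
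Each nontrivial frozen subgroup of $\La$ lies in a floe. Floes are convex-cocompact, root-closed and self-normalising.
\end{lem}
\begin{proof}
Consider an active twist $\tau=\tau_x$ with $x\in X=\Fix(K)$. We first show that the subgroup of $\La$ fixed by $\tau^n$ is convex-cocompact and independent of $n\neq0$.

If $\tau^n(\lambda)=\lambda$, then $\Phi^n$ fixes $[x,\lambda x]$, so $\tau^n$ fixes the multipliers on this segment. By \eqref{bend}, the reduced form of $w(x,\lambda x)$ has $r\leq1$. Since $\tau^n(\lambda)=\lambda$, it must have $r=0$. Conversely, $r=0$ implies that $\tau(\lambda)=\lambda$.

On each subtree $X_\zeta=X\cap T_\zeta$, the orientation of edges defines a height function, up to an additive constant. The stabiliser $Z_\La(\bar\zeta)$ shifts heights by a homomorphism $\eta$ to $\Z$. The twist based in $X_\zeta$ acts on this stabiliser by $c\mapsto\bar\zeta^{\eta(c)}c$. If $Z_\La(\bar\zeta)$ is frozen, this forces $\eta=0$. Otherwise $Z_\La(\bar\zeta)$ is cyclic, and $\eta=0$ because $\zeta$ is elliptic.

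Now fold each $X_\zeta$ onto its interval of heights. We obtain a $\La$-tree whose edge groups are the centralisers $Z_\La(\bar\zeta)$. The elements $\lambda$ with $r=0$ form the stabiliser of the image of $x$, which is convex-cocompact by Lemma~\ref{basics}(6).

Let $B\neq1$ be frozen. Enlarging $B$, assume that $C=Z_\La(B)$ is minimal among the centralisers of frozen groups containing $B$. If $C\neq1$, then $Z_\La(C)$ is frozen by Lemma~\ref{generic}(1), and it is a floe by minimality of $C$.

If $C=1$, pick a finitely generated $E\leq B$ with trivial centraliser and add it to $\F$. Choose finitely many twists that virtually generate $O$, and base the active ones at vertices fixed by $\wt E$. Their common fixed subgroup $P\leq\La$ is convex-cocompact and frozen. If $B'\geq E$ is frozen, then a power of each of these twists is inner on $B'$ and is the identity on $E$. That power is then the identity on $B'$, so $B'\leq P$. Thus $P$ is a floe containing $B$.

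Floes are root-closed by uniqueness of roots. They contain their centralisers by Lemma~\ref{generic}(1). So they are self-normalising by Lemma~\ref{basics}(4).
\end{proof}

\subsection{Pairs of floes}
Two floes $P,Q$ are \emph{inseparable} if, in every $\F$-tree in which $\wt P$ and $\wt Q$ are elliptic, no edge of the bridge between them has stabiliser $K$.

\begin{prop}\label{pair}
\begin{enumerate}
\item Distinct floes intersect trivially.
\item No inseparable pair of distinct floes is periodic.
\end{enumerate}
\end{prop}
\begin{proof}
We treat two cases in parallel.
\begin{itemize}
\item \emph{Case I}: part~(1) fails. Pick $d\neq1$ lying in two floes. Choose a floe $P\geq Z_\La(d)$ and a floe $Q\neq P$ containing $d$.
\item \emph{Case II}: part~(1) holds and $(P,Q)$ violates part~(2). Here each floe contains the centralisers of its nontrivial elements.
\end{itemize}
In both cases, $\langle P,Q\rangle$ is not frozen. We add $P$ and $Q$ to $\F$. In this proof, all trees are $\F$-trees in which $K$ is elliptic. \emph{The bridge} $[p,q]$ is the one from $\wt P$ to $\wt Q$.

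For an edge $f$ of the bridge, put $Z_f=Z(G_f)\leq H$. In Case I, we have $\ov{Z_f}\leq Z_\La(d)\leq P$. In Case II, we have $Z_f\neq H$, so $\ov{Z_f}$ is frozen whenever it is non-abelian. In both cases:
\begin{equation}\label{absorb}
\text{if $Z_f$ is non-abelian and $\ov{Z_f}\cap P\neq1$, then $Z_f\leq\wt P$.}
\end{equation}
In Case II, this statement and those below also hold with $P$ and $Q$ exchanged. In Case I, only the statements about $P$ are needed.

\step{1}{For each active twist, the reduced form of $w(p,q)$ is $uv$, where $u\in\wt P$ and $v\in\wt Q$ are powers of multipliers, possibly trivial. In Case I, we can take $v=1$.}
In Case I, all multipliers on the bridge fix $p$. Each therefore fixes all earlier edges, so they all coincide.

In Case II, write $w(p,q)=\zeta_1^{n_1}\cdots\zeta_r^{n_r}$ and compute in $\La$. There are $n>0$ and $g\in\La$ such that $\tau_p^n$ takes $(P,Q)$ to $(P^g,Q^g)$. Then $g$ and $\Phi^n$ agree on the bridge. By \eqref{bend}, the element $k_i=w_{i-1}^{-1}g$ commutes with $\zeta_i$, and so does $k_{i+1}=\zeta_i^{-nn_i}k_i$. As floes are self-normalising, $k_1\in P$ and $k_{r+1}\in Q$.

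If all $k_i$ were nontrivial, they would all lie in $P$, contradicting $P\cap Q=1$. So $k_s=1$ for some $s$. If $s<r$, then $k_{s+1}=\zeta_s^{-nn_s}$ commutes with $\zeta_{s+1}$, which is impossible. Similarly, $s\geq3$ is impossible. So $r\leq s\leq2$. Finally, $s=2$ implies that $\zeta_1\in P$, and $s=r$ implies that $\zeta_r\in Q$.

\step{2}{The group $\Pi$.}
Let $\mathcal G\leq\Aut(G;\F^t)$ be generated by the automorphisms $\ad(u^{-1})\tau_p$, over all active twists. Such an automorphism acts on $P$ as $\ad(\bar u^{-1})$ and on $Q$ as $\ad(\bar v)$. We get a homomorphism
\[ \rho\colon\mathcal G\to\Inn(P)\x\Inn(Q) \]
to a special group. Let $\Pi$ be its image. We denote elements of $\Pi$ by pairs of conjugating elements.

Suppose that $\psi\in\mathcal G$ acts on $\langle P,Q\rangle$ as $\ad(g)$, with $g\in\La$. Then $g\in P\cap Q$. So $g$ fixes every bridge and commutes with all the elements $\bar u,\bar v$ of Step~1. Hence $\rho(\psi)$ is central in $\Pi$. Let $O^1\leq O$ be the finite-index subgroup generated by all twists relative to $\F$. We conclude that
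\[ M=O^1/\big(O^1\cap O(\langle P,Q\rangle)\big) \]
is the quotient of $\Pi$ by a central subgroup. We will show that $M$ is virtually special. By Lemmas~\ref{transfer} and~\ref{ext}(a), this contradicts Assumption~\ref{ass}.

Call $f$ a \emph{$P$-edge} if it lies on the bridge of some tree and $Z_f$ is a non-abelian subgroup of $\wt P$. We will often use the following consequence of \eqref{star}. If each edge group of a tree commutes with some conjugate of a subgroup $Z$, then no non-central element of $Z$ fixes an edge.

\step{3}{Each $P$-edge $f$ gives a subgroup $D_f\leq\Pi$. It is either one-sided, namely $\{(y,1)\mid y\in Z_f\}$, or diagonal, namely $\{(y,y^g)\mid y\in Z_f\}$ for some $g\in G$ with $Z_f^g\leq\wt Q$.}
Put $Z=Z_f$, and collapse all edges outside the orbit of $f$ to get a tree $T_f$. Here $\Fix(Z)=\{p\}$, so $G_f$ fixes $p$. If $gf$ is the first edge of the bridge, then $G_f\leq G_{gf}$, so $Z^g\leq Z$. Hence $g$ normalises $Z$ and fixes $p$. Thus $f$ is itself the first edge. Each $y\in Z$ defines a twist on $T_f$, and we let $D_f$ be the image of these twists in $\Pi$.

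Write the edges of the bridge as $g_if$. Proper root-closed subgroups of $Z$ have infinite index, so finitely many of them cannot cover $Z$. We can therefore choose a non-central $y\in Z$ that commutes with $g_i^{-1}g_j$ only if all of $Z$ does.

For this $y$, the edges with a given multiplier form a star around its unique fixed vertex. So two bridge edges with the same multiplier are consecutive and oppositely oriented, and they cancel for all elements of $Z$. The first edge does not cancel. By Step~1, at most one other edge $gf$ survives.

If there is no such edge, $D_f$ is one-sided. Otherwise we are in Case II and $y^g\in\wt Q$. Then $gp=q$ and $gf$ is the last edge of the bridge. By \eqref{absorb}, $Z^g\leq\wt Q$, and $D_f$ is diagonal.

\step{4}{Let $u\neq1$ be as in Step~1. If $\mathcal G$ does not fix $\bar u$, then $u\in Z_f$ for some $P$-edge $f$.}
Let $u$ be a power of the multiplier $\zeta$ in the tree $T$, and choose $\psi\in\mathcal G$ moving $\bar u$. Since $\psi$ is inner on $\wt P\cap H$, the element $\zeta'=\psi(\zeta)\in\wt P$ is conjugate to $\zeta$. So $\zeta$ and $\zeta'$ do not commute.

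As $\bar\zeta$ is not central in $P$, the group $\wt P$ does not fix the vertex $T_\zeta$ of $T^\flat$. So the bridge of $T^\flat$ contains an edge at this vertex. The tree $U(Z(\zeta))$ dominates both $T^\flat$ and its $\psi$-translate. Its bridge therefore has edges $f',f$ with $G_{f'}\leq Z(\zeta')$ and $G_f\leq Z(\zeta)$.

Say that $f$ is at least as far from $p$ as $f'$; the other case is symmetric. The group $G_f$ preserves $\Fix(\zeta)$, which contains $p$ but not $f'$. So $G_f$ fixes $f'$, and $Z_f$ contains both $\zeta$ and $\zeta'$. By \eqref{absorb}, $f$ is a $P$-edge.

\step{5}{Let $Z=Z_f$ be maximal among the groups coming from $P$-edges. Then $\mathcal G$ preserves $Z$. Moreover, either $\Pi$ contains $(Z,1)$, or $D_f$ is normal in $\Pi$.}
Take $\psi\in\mathcal G$. The group $\psi(Z)$ is conjugate to $Z$, so $U=U(Z(Z))$ dominates both $T_f$ and its $\psi$-translate. Consider the edges of the bridge of $U$ whose stabiliser commutes with a conjugate of $Z$ contained in $\wt P$. Among them are edges whose stabilisers commute with $Z$ and with $\psi(Z)$, respectively.

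Let $e$ be the one farthest from $p$. These conjugates of $Z$ fix only $p$, so $G_e$ fixes $p$ and all earlier edges. Hence $Z_e$ contains $Z$ and $\psi(Z)$. By \eqref{absorb} and maximality, $Z=Z_e=\psi(Z)$.

Suppose now that $\Pi$ does not contain $(Z,1)$. Then $D_f$ and $D_e$ are diagonal, with conjugating elements $g$ and $h$ respectively. We show that $D_f=D_e$.

Define $e^*$ like $e$, with $P$ and $Q$ exchanged. Then $Z^g\leq Z_{e^*}$, and $e^*$ is a $Q$-edge. If $D_{e^*}$ were one-sided, $\Pi$ would contain $(1,Z^g)$ and hence $(Z,1)$. So $D_{e^*}$ is diagonal.

In $U$, we have $hp=q$, since this is the only vertex fixed by $Z^h$. The edge $he$ lies on the bridge, so $d(q,e^*)\geq d(q,he)=d(p,e)$. The same argument for $e^*$ gives the opposite inequality. Thus $e^*=he$.

Let $\pi\colon U\to T_f$ be equivariant, and let $x$ be the endpoint of $e$ closer to $q$. By the choice of $e$, no edge of $[x,q]$ is mapped over $f$. So $f$ is the first edge of $[p,\pi(x)]$. Likewise, by the choice of $e^*$, the edge $gf$ is the first edge of $[q,\pi(hx)]=h[p,\pi(x)]$. Hence $gf=hf$. So $g^{-1}h$ centralises $Z$, and $D_f=D_e$.

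The same argument for the $\psi$-translate of $T_f$ gives $\rho(\psi)D_f\rho(\psi)^{-1}=D_e$. So $D_f$ is normal.

\step{6}{Conclusion.}
Let $Z$ be maximal as in Step~5, on either side, and let $Y$ be a factor of $Z$. By Step~5 and Lemma~\ref{basics}(5), there is a normal subgroup $D_Y\lhd\Pi$, one-sided or diagonal, that projects isomorphically onto $Y$.

Choose a maximal family $D_1,\dots,D_k$ of pairwise commuting subgroups of this kind. It is finite, as abelian subgroups of a special group have bounded rank. Let $C\lhd\Pi$ be its centraliser. By Lemma~\ref{basics}(4), $\Pi$ acts on each $D_i$ virtually by inner automorphisms. So $D_1\x\dots\x D_k\x C$ has finite index in $\Pi$.

For any $D_Y$, we have $[D_Y,C]\leq D_Y\cap C$. If this intersection were nontrivial, Lemma~\ref{normal} would show that $D_Y$ commutes with all $D_i$. This is impossible, as the family is maximal and $D_Y$ is non-abelian. So $C$ acts trivially on every factor of every maximal $Z$. It also acts trivially on the centre of $Z$ by \eqref{star}, and hence on $Z$.

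By Step~4, $C$ now commutes with every generator of $\Pi$. So $C$ is central. It follows that the finitely generated group $M$ is virtually the product of $D_1\x\dots\x D_k$ with an abelian group. Thus $M$ is virtually special, as required.
\end{proof}

\section{Surfaces and free products}\label{s:surfaces}

This section rules out twists whose multipliers are not frozen, after passing to a free factor of $\La$.

By Proposition~\ref{pair}(1), only finitely many conjugacy classes of floes contain nontrivial members of $\J$. We call these floes \emph{marked}, and we add representatives to $\F$. The set $\F$ is now fixed. Let $\ov\E$ be the image in $\La$ of the family $\E(N)$ of Lemma~\ref{periph}. The class of $\La$-trees relative to $\ov\E$ is $O^0$-invariant.

\begin{lem}\label{relative}
Let $T$ be a one-edge splitting relative to $\F$, with an edge $e$ fixed by $K$. Suppose that $G_e=K$, or that $G_e$ commutes with a generic element of $H$. Then the $\La$-tree $\Fix(K)$ is relative to $\ov\E$.
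\end{lem}
\begin{proof}
If $K$ fixes $ge$, then $g\in N$, by Lemma~\ref{basics}(3) or Lemma~\ref{generic}(3). So $\Fix(K)$ has stabiliser $N$, and its translates pairwise share at most a vertex. The dual tree is $N$-peripheral, and its boundary family is elliptic in $\Fix(K)$. Now apply Lemma~\ref{periph}(2).
\end{proof}

\begin{lem}\label{lift}
Let $\Sigma\leq\La$ be a convex-cocompact subgroup that is a nontrivial free product or a closed hyperbolic surface group. Suppose that there is a cocompact $\wt\Sigma$-peripheral tree, with $E_1,\dots,E_m$ as in Remark~\ref{extend}. Let $M\leq\Out(\Sigma)$ be inner on each $\ov{E_j}$. Then there is a homomorphism $\wt M\to O^0$ whose image preserves the conjugacy class of $\Sigma$ and induces a finite-index subgroup of $M$. The kernel $C$ of $\wt M\to M$ has the property in Lemma~\ref{ext}(b).
\end{lem}
\begin{proof}
Consider the group of tuples $(\alpha;\lambda_j)$ with $[\alpha]\in M$, $\lambda_j\in\Sigma$ and $\alpha=\ad(\lambda_j)$ on $\ov{E_j}$. For a characteristic finite-index subgroup $\Sigma'\leq\Sigma$, let $\wt M(\Sigma')$ be the finite-index subgroup where $\alpha$ is trivial on $\Sigma/\Sigma'$ and all $\lambda_j$ lie in $\Sigma'$.

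Choose such a subgroup $\Sigma_1$ inside $\ov{H_0}$. Identify it with its lift to $H_0$, and put $\wt M=\wt M(\Sigma_1)$. The group $\wt\Sigma$ is the fibre product of $\Sigma$ and $\wt\Sigma/\Sigma_1$ over $\Sigma/\Sigma_1$. So each tuple in $\wt M$ gives an automorphism $(\alpha,\mathrm{id})$ of $\wt\Sigma$. It is the identity on $K$ and equals $\ad(\lambda_j)$ on $E_j$. Remark~\ref{extend} gives the required homomorphism.

The kernel $C$ consists of tuples $(\ad(\lambda);\lambda c_j^{-1})$, and it is a finite-index subgroup of $\Sigma\x\prod_jZ_\Sigma(\ov{E_j})$. Centralisers are virtual retracts of $\Sigma$. So each finite-index subgroup of $C$ contains all tuples with $\lambda,c_j\in\Sigma_2$, for some finite-index subgroup $\Sigma_2\lhd\Sigma$.

The profinite completion of $\Sigma$ has trivial centre \cite{And,RZ}. Hence there is a characteristic finite-index $\Sigma_3\leq\Sigma_1\cap\Sigma_2$ such that every element that is central modulo $\Sigma_3$ lies in $\Sigma_2$. Then $C\cap\wt M(\Sigma_3)$ lies in the given subgroup.
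\end{proof}

\begin{prop}\label{factor}
There is a finitely generated, periodic, non-frozen subgroup $\La_1\leq\La$ with the following properties.
\begin{enumerate}
\item In an $\F$-tree in which $K$ is elliptic, no edge of the minimal subtree $\Min(\La_1)$ has stabiliser $K$.
\item For each active twist, the multipliers on $\Min(\La_1)$ are frozen.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\La=\La_1*\dots*\La_k*F_r$ be a Grushko decomposition relative to $\ov\E$. The $\La_i$ are periodic and convex-cocompact.

Suppose that all $\La_i$ are frozen. Then the decomposition is nontrivial, and a finite-index subgroup of $O$ maps to $M=\Out(\La;\{\La_i\}^t)$. The kernel is virtually poly-classical by Lemma~\ref{transfer}.

The group $M$ acts cocompactly on the contractible spine of the outer space of \cite{GL07}. In its finite-index subgroup acting trivially on $H_1(F_r;\Z/3)$, cell stabilisers act trivially on the quotient graphs. So they are products of groups $\La_i^{d_i}/Z_{\La_i}(\La_i)$, with the centre embedded diagonally. These are of type F, so $M$ is of type VF. Lemmas~\ref{lift} and~\ref{ext}(b) now contradict Assumption~\ref{ass}.

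So we may assume that $\La_1$ is not frozen. Part~(1) follows from Lemma~\ref{relative}, after collapsing to a single orbit of edges.

Suppose that part~(2) fails for a multiplier $z$, which must then be generic. By Lemma~\ref{relative}, $\La_1$ splits relative to $\ov\E$ over a subgroup of the cyclic group $Z_\La(\bar z)$. This subgroup is nontrivial, as $\La_1$ is a Grushko factor. Applying $O^0$, we find relative splittings of $\La_1$ over infinitely many cyclic groups, no two of which are commensurable up to conjugacy.

Consider a cyclic JSJ tree of $\La_1$ relative to $\ov\E$; see \cite[Sections~5 and~6]{GL17} for what follows. Non-cyclic abelian subgroups lie in marked floes, so they are universally elliptic. Hence the flexible vertex groups are quadratically hanging surface groups. Each edge group of a relative cyclic splitting contains an edge group of the JSJ tree, or the group of a simple closed curve on one of these surfaces. So some flexible vertex group $\Sigma$ has infinitely many simple closed curves.

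Let $M\leq\Out(\Sigma)$ consist of the classes that are inner on the boundary subgroups. This is an infinite, finite-index subgroup of the mapping class group, and it is of type VF \cite{GL15}. Blowing up the vertex of $N$ in the tree of Lemma~\ref{periph} gives a $\wt\Sigma$-peripheral tree to which Lemma~\ref{lift} applies. In particular, $\Sigma$ is not frozen.

The group $\Sigma$ is periodic and self-normalising in $\La$. Its boundary subgroups are its maximal nontrivial universally elliptic subgroups. So a finite-index subgroup of $O$ maps to $M$, with kernel of finite index in $O(\Sigma)$. Lemmas~\ref{transfer}, \ref{lift} and~\ref{ext}(b) again contradict Assumption~\ref{ass}.
\end{proof}

\begin{rmk}\label{insep}
Two floes $P,Q$ that meet $\La_1$ nontrivially are inseparable. Indeed, a nontrivial element of $P\cap\La_1$ fixes a segment joining $\Fix(\wt P)$ to $\Min(\La_1)$, or to a given $\La_1$-fixed vertex. No edge of this segment has stabiliser $K$. The same holds for $Q$.
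\end{rmk}

\section{Proof of the main results}\label{s:proofs}

It remains to find a periodic pair of distinct floes meeting $\La_1$.

\begin{proof}[Proof of Theorem~\ref{B}]
We derive a contradiction from Assumption~\ref{ass}. Fix finitely many twists relative to $\F$ that virtually generate $O$.

Call $B\leq\La_1$ \emph{tame} if it is generated by a finite set together with finitely many subgroups of marked floes. Consider the tame, periodic, non-frozen subgroups of $\La_1$; the group $\La_1$ is one of them. Choose such a $B$ on which the largest number of our generators are inner. It is not cyclic, since periodic cyclic groups are frozen. By Lemma~\ref{generic}(1), it is therefore non-abelian.

Some generator $\tau$ is not inner on $B$. It is active, and $B$ is not elliptic in its tree $T$. Let $z$ be a multiplier on the minimal subtree of $B$. It is frozen by Proposition~\ref{factor}(2).

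Put $U=U(Z(z))$. This tree dominates $T^\flat$. So a subgroup of $\La$ that is elliptic in $U$ is either elliptic in $T$, or centralises the image of a conjugate $z^g\in H$. Such conjugates lie outside $A$ by \eqref{star}, and they are frozen. Hence:
\begin{equation}\label{alt}
\text{if $B'\leq\La$ is elliptic in $U$, then $\tau$ is inner on $B'$ or $B'$ is frozen.}
\end{equation}
In particular, $B$ is not elliptic in $U$.

\step{1}{Labels.}
Let $f$ be an edge of $\Fix(K)\subseteq U$ with $G_f\neq K$. Then $Z(G_f)$ is a proper subgroup of $H$ containing a conjugate $z^g$. We use Lemma~\ref{generic} to give $f$ a \emph{label}.
\begin{itemize}
\item If $z$ is generic, then so is $z^g$. The label is the maximal cyclic subgroup $Z_\La(\ov{z^g})$, which contains the image of $Z(G_f)$.
\item Otherwise, the image of $Z(G_f)$ lies in a unique marked floe, and this is the label.
\end{itemize}
Labels are frozen, self-normalising and elliptic in $U$. They contain the centralisers of their nontrivial elements, and distinct labels intersect trivially.

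Let $f$ have label $R$, and let $r$ be a vertex fixed by $\wt R$. Then all edges between $f$ and $r$ have label $R$. Indeed, $G_f$ fixes the segment from $f$ to $\Fix(z^g)$, and $z^g$ fixes the rest. So each such edge $f'$ has $G_{f'}\neq K$, and $Z(G_{f'})$ lies in $Z(G_f)$ or in $Z(z^g)$.

By Proposition~\ref{factor}(1), all edges of $\Min(B)\subseteq U$ are labelled. By the previous paragraph, those with a given label form a subtree. Let $S$ be the minimal $B$-invariant subtree of the dual tree. This is a version of the tree of cylinders of \cite{GL11}. As $B$ is tame, it acts cocompactly on $S$.

\step{2}{The tree $S$ is virtually $O$-invariant.}
If $b\in B$ is elliptic in $U$, then it is elliptic in $S$. Otherwise, let $\Lab(b)$ be the set of labels on its axis. This set has more than one element, since labels are self-normalising and elliptic. So the translation length of $b$ in $S$ is $2\,|\Lab(b)/\langle b\rangle|$.

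Let $\varphi\in\Aut(G;\F^t)$ preserve $H$, $\wt B$ and the conjugacy class of $z$. Such automorphisms represent a finite-index subgroup of $O$. The tree $U$ and its $\varphi$-translate dominate each other. If a labelled edge is mapped over another edge, then the two have the same label. So the set $\Lab(b)$ is the same in both trees, and $\Lab(\varphi(b))=\varphi(\Lab(b))$. Thus $\varphi$ preserves the length function of $S$.

No nontrivial element of $B$ fixes two label vertices of $S$. As $B$ is not virtually abelian, the action is irreducible. By \cite{CM}, $\varphi$ is induced by an automorphism of $S$.

\step{3}{Conclusion.}
By Step~2, the vertex groups of $S$ are periodic. The edge groups lie in labels, so they are cyclic or contained in marked floes. Each vertex group is generated by a finite set, finitely many incident edge groups, and conjugates of the finitely many subgroups used to generate $B$. So the vertex groups are tame. They are elliptic in $U$. By \eqref{alt} and the choice of $B$, they are all frozen.

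Suppose that they are all trivial. Then a finite-index subgroup of $O$ acts on the free group $B$ through the automorphisms of the finite graph $S/B$. So $B$ is frozen, a contradiction.

Otherwise, consider a segment of $S$ whose endpoints have nontrivial stabiliser and whose interior vertices have trivial stabiliser. Vertices with trivial stabiliser have finite valence, so there are finitely many $B$-orbits of such segments of any given length. By Step~2, the floes containing the two endpoint stabilisers form a periodic pair. By Remark~\ref{insep} and Proposition~\ref{pair}(2), they coincide.

It follows that a single floe $P$ contains all vertex groups of $S$. Then $B$ normalises $P$, so $B\leq P$ is frozen. This is the final contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} and Corollary~\ref{C}]
The statement on $\Out(G)$ is Theorem~\ref{B} with $\F=\emptyset$. The pointwise stabiliser of $E$ in $\Aut(G)$ maps onto $\Out(G;\{E\}^t)$ with kernel $Z(E)/Z(G)$. By \eqref{star}, this kernel is a centraliser in the special group $G/Z(G)$, so it is of type F. Hence the preimage of a finite-index subgroup of type F is of type F. Taking $E=1$ gives the statement on $\Aut(G)$.
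\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $G\lhd G'$ be the special subgroup, and let $\Psi\leq\Out(G)$ be the image of $G'$. It is a finite $p$-group. Consider the automorphisms of $G'$ that preserve $G$ and act trivially on $G'/G$, modulo conjugations by elements of $G$. This group maps to $\Out(G')$ with finite kernel and finite-index image. It also maps to the centraliser of $\Psi$ in $\Out(G)$ with finite kernel and finite-index image. This follows from \cite{Wel}, as the groups $H^i(G'/G;Z(G))$ are finite for $i=1,2$.

Hamilton showed that, in a group of finite virtual cohomological dimension and type $FP_\infty$ over $\mathbb F_p$, the centraliser of a subgroup of order $p$ is of type $FP_\infty$ over $\mathbb F_p$ \cite[Section~6]{Ham}. By Theorem~\ref{A}, this applies to $\Out(G)$. Apply it to a central subgroup of $\Psi$ of order $p$, divide the centraliser by that subgroup, and repeat. We find that the centraliser of $\Psi$ is of type $FP_\infty$ over $\mathbb F_p$. Hence so is $\Out(G')$.
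\end{proof}

\end{document}
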